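\documentclass[letterpaper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[leqno]{amsmath}
\usepackage{amsfonts,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Mbar}{\overline{\mathscr{M}}}
\newcommand{\hk}{\hat\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\hyp}{\mathsf{hyp}}
\newcommand{\Ar}{\mathsf{Ar}}
\DeclareMathOperator{\adeg}{\widehat{deg}}
\DeclareMathOperator{\dist}{dist}
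\DeclareMathOperator{\disc}{disc}

\title{Liouville action, Deligne pairing for hyperbolic metrics,\\
and curves of least height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a stable $n$-pointed curve of genus $g$ over a number field, the Deligne pairing of the log dualizing sheaf with itself, taken with the hyperbolic metric, defines a canonical height. We prove that the height of a smooth curve is at least
$(2g-2+n)\bigl(24\zeta'(-1)-1+\frac83\log2\bigr)+(3g-3+n)\frac54\log3$.
Equality holds only for the thrice-punctured line and the once-punctured elliptic curve with $j=0$. This determines the two smallest values of the height on every moduli space $\Mbar_{g,n}$, and all the points where they are attained. The proof rests on two properties of the Liouville action: it is strongly subadditive in the set of punctures, and among once-punctured tori it is extremal at the hexagonal one.
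\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and statement of the results}

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over a number field $K$. Let $D$ be a set of $n$ rational points, and suppose that $\chi=2g-2+n$ is positive. After enlarging $K$, the pair $(X,D)$ has a stable model over $\OO_K$. At each complex embedding, the complete metric of curvature $-1$ on $X\setminus D$ gives the sheaf $\omega(D)$ a hermitian metric, which is singular along $D$ but good in the sense of Mumford.

Deligne's pairing \cite{De2} extends to such metrics by the work of Bost and K\"uhn \cite{Bo,Ku}. Aldrovandi \cite{Ald} realized the extended pairing as a cup product in Hermitian-holomorphic Deligne cohomology. He also showed that the self-pairing of $T_X(-D)$, corrected by the area, is a Liouville action whose critical point is the hyperbolic metric. We are concerned with the critical \emph{value}, that is, with
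\[
 \hk(X,D)=\frac1{[K:\QQ]}\,
 \adeg\,\bigl\langle\omega(D)_\hyp,\omega(D)_\hyp\bigr\rangle .
\]
This number depends only on the pointed curve over $\overline\QQ$. It is the height of the corresponding point of $\Mbar_{g,n}$ for the ample class $\kappa_1$, with the metric whose curvature is the Weil--Petersson form.

Over a function field the analogous number is nonnegative, and vanishes only for isotrivial families. Over a number field, Faltings \cite{Fa} proved nonnegativity for $n=0$ when the Arakelov metric is used instead of the hyperbolic one. For $\hk$ itself, the continuity of the metric on $\Mbar_{g,n}$ \cite{Wo,Fr} gives a lower bound by an unspecified constant depending on $g$ and $n$. Exact formulas for hyperbolic self-intersections are known for modular and Shimura curves \cite{Ku,Yu}. They are also known for the line with three weighted points, where Andreasson and Berman \cite{AB} obtain sharp bounds as the weights vary. In particular \cite{Fr,AB},
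\begin{equation}\label{eq:k0}
 \kappa_0:=\hk(\PP^1,\{0,1,\infty\})
 =24\zeta'(-1)-1+\tfrac83\log2=-3.1217149\ldots
\end{equation}
To our knowledge the minimum of $\hk$ was not known on any moduli space of positive dimension. The model for such a result is Deligne's theorem \cite{De1} that the Faltings height of elliptic curves is least at $j=0$.

Our main result, Theorem~\ref{thm:main}, is that for all $g$ and $n$
\begin{equation}\label{eq:main}
 \hk(X,D)\ \geq\ (2g-2+n)\,\kappa_0+(3g-3+n)\,\tfrac54\log3 .
\end{equation}
Equality holds for exactly two smooth curves: the line with three points, and the elliptic curve with $j=0$ marked at one point. Thus neither constant can be increased.

The height of a nodal curve is the sum of the heights of its components. It follows that on every $\Mbar_{g,n}$ the minimum is $\chi\kappa_0$, attained exactly at the totally degenerate curves. The next value exceeds it by $\frac54\log3$ if $g\geq1$, and by $\frac52\log3-\frac43\log2$ if $g=0$ and $n\geq4$ (Corollary~\ref{cor:stable}). We also get a lower bound for the heights of all subvarieties of $\Mbar_{g,n}$, and a bound of Minkowski type for Belyi maps. We do not determine the minimum over the open part $\mathscr M_{g,n}$ when its dimension exceeds one.

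Two statements about the Liouville action carry the proof. The first is strong subadditivity in the set of punctures (Theorem~\ref{thm:ssa}). The finite places obey an inequality in the same direction, so that $\hk(X,D)$ is supermodular in $D$. This reduces genus zero to four points. The argument is the classical exchange of two functions for their maximum and minimum, familiar from capacity theory. Kraus and Roth \cite{KR} proved a related pointwise inequality for Poincar\'e densities.

The second statement is that the normalized action of a once-punctured torus has its global extremum at the hexagonal lattice (Theorem~\ref{thm:hex}). It settles the types $(1,1)$ and $(0,4)$ together. We first compare the torus with a disk of the same area, in the spirit of Lieb and Narnhofer \cite{LN}. This loses less than $0.00031$. We recover the loss by estimating the Weil--Petersson metric near the hexagonal point, using the metric with which Ahlfors \cite{Ahl} bounded Landau's constant.

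\subsection{Organization}

Section~\ref{sec:action} treats the Liouville action over $\CC$, and section~\ref{sec:pairing} expresses $\hk$ in terms of it. Section~\ref{sec:hex} deals with tori, and section~\ref{sec:high} with genus at least two. The main theorem and its consequences are in section~\ref{sec:main}.

\subsection{Conventions and notations}

A conformal metric $e^{2u}\abs{dz}^2$ gives the norm $\norm{dz}=e^{-u}$ on differentials. It has curvature $-1$ when $\Delta u=e^{2u}$, where $\Delta=\partial_x^2+\partial_y^2$. The Chern form of a metrized line bundle with local frame $s$ is $\frac1{2\pi}\Delta(-\log\norm s)\,dx\,dy$.

Sums over $\sigma$ run over all embeddings $K\to\CC$. For a hermitian line bundle $L$ over $\OO_K$ and $0\neq s\in L$, we have $\adeg L=\log\#(L/\OO_Ks)-\sum_\sigma\log\norm s_\sigma$. Intersection multiplicities above a prime $\mathfrak p$ are weighted by $\log N\mathfrak p$, and their total is written $(P\cdot Q)_\fin$.

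We put $\rho=e^{\pi i/3}$ and $\ell(\eps)=\log\log(1/\eps)$, and
\[
 \gamma_1=\tfrac54\log3=1.3732653\ldots,\qquad
 \gamma_0=\tfrac52\log3-\tfrac43\log2=1.8223\ldots
\]
The normalization in \eqref{eq:k0} is as follows. With all three weights equal to $1$, \cite[Thm.~1.1]{AB} gives $12\zeta'(-1)-\frac12+\frac13\log2-\frac12\log\frac\pi2$ for half the self-intersection, the metric having area $1$. Doubling this and adding $\log2\pi$ gives \eqref{eq:k0}. The same value results from \cite[Thm.~A]{Fr} and the formula for $Z'(\Gamma(2),1)$ stated there.

\section{The Liouville action with cusps}
\label{sec:action}

\subsection{Cuspidal metrics}

In this section $X$ is a compact Riemann surface and $D$ is a set of $n$ points with $\chi>0$.

\begin{definition}
A conformal metric on $X\setminus D$ is \emph{cuspidal} if the logarithm of its density is locally Lipschitz and, in a coordinate $t$ centered at any point of $D$, its length element is
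\[
 \frac{e^{\alpha}\abs{dt}}{\abs t\log(1/\abs t)},
 \qquad\text{with}\quad\lim_{t\to0}\alpha=0,\quad\nabla\alpha\in L^2 .
\]
\end{definition}

The condition does not depend on $t$. The hyperbolic metric satisfies it, with $\alpha=0$ in a suitable coordinate.

Fix a smooth conformal metric $ds_0^2$ on $X$, with curvature $K_0$ and area form $dA_0$. At each point of $D$ choose $t$ with $\abs{dt}=ds_0$ at that point, and let $X_\eps$ be the complement of the disks $\abs t<\eps$. For a cuspidal metric $e^{2v}ds_0^2$ set
\begin{equation}\label{eq:S}
 S[v]=\lim_{\eps\to0}\Bigl(\frac1{2\pi}\int_{X_\eps}
 \bigl(\abs{\nabla v}^2+2K_0v+e^{2v}\bigr)dA_0
 +n\log\eps+2n\,\ell(\eps)\Bigr).
\end{equation}
To see that the limit exists, write $v=-\log\abs t+w$ near a cusp, and let $\bar w(r)$ be the mean of $w$ on $\abs t=r$. Then $w\in W^{1,2}$, $\bar w(\eps)=-\ell(\eps)+o(1)$, and
\[
 \frac1{2\pi}\int_{\eps<\abs t<r}\bigl(\abs{\nabla v}^2-\abs{\nabla w}^2\bigr)
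 =\log\frac r\eps+2\bar w(\eps)-2\bar w(r).
\]
The disks may be replaced by any regions lying between concentric disks of radii $\eps(1+o(1))$. Let $v_D$ correspond to the hyperbolic metric, and write $S(D)=S[v_D]$. The next lemma is the usual global form of the variational principle of refs.\ \cite{ZT,Ald}.

\begin{lemma}\label{lem:min}
For every cuspidal metric, $S[v]\geq S(D)$, with equality only for $v=v_D$.
\end{lemma}
\begin{proof}
Write $v=v_D+w$ and integrate by parts, using $\Delta_0v_D=K_0+e^{2v_D}$. The boundary terms tend to zero, because $w\to0$ and $\abs{\nabla v_D}=O(1/\abs t)$ at the cusps. We get
\[
 S[v]-S(D)=\frac1{2\pi}\int_X
 \bigl(\abs{\nabla w}^2+e^{2v_D}(e^{2w}-1-2w)\bigr)dA_0 .\qedhere
\]
\end{proof}

\subsection{Strong subadditivity}

\begin{theorem}\label{thm:ssa}
Let $A,B\subset X$ be finite sets such that $X\setminus(A\cap B)$ is hyperbolic. Then
\[
 S(A\cup B)+S(A\cap B)\leq S(A)+S(B).
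\]
The inequality is strict unless one of $A$, $B$ contains the other.
\end{theorem}
\begin{proof}
Put $v_+=\max(v_A,v_B)$ and $v_-=\min(v_A,v_B)$. Near a point of $A\setminus B$ we have $v_+=v_A$ and $v_-=v_B$, and symmetrically near $B\setminus A$. Near a point of $A\cap B$ we are taking the maximum and minimum of the two functions $\alpha$. Hence $v_+$ is cuspidal for $A\cup B$, and $v_-$ is cuspidal for $A\cap B$.

Almost everywhere, the integrands in \eqref{eq:S} for $v_+,v_-$ are those for $v_A,v_B$, in some order. The counterterms also have the same sum. So $S[v_+]+S[v_-]=S(A)+S(B)$, and Lemma~\ref{lem:min} gives the inequality.

Equality forces $v_+=v_{A\cup B}$. If $A\not\subset B$, then $v_{A\cup B}=v_A$ on a nonempty open set, and the Schwarz--Pick lemma gives $B\subset A$.
\end{proof}

\subsection{Spheres and tori}

Let $D=Z\cup\{\infty\}\subset\PP^1$, with hyperbolic metric $e^{2u}\abs{dz}^2$ on $\CC\setminus Z$. The action of Zograf and Takhtajan \cite{ZT}, divided by $2\pi$, is
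\[
 S^\flat(Z)=\lim_{\eps\to0}\Bigl(\frac1{2\pi}\int_{X_\eps}
 \bigl(\abs{\nabla u}^2+e^{2u}\bigr)dx\,dy+n\log\eps+2\chi\,\ell(\eps)\Bigr),
\]
where $X_\eps$ is defined with the coordinates $z-a$, $a\in Z$, and $1/z$.

For a lattice $\Lambda\subset\CC$, let $S(\Lambda)$ be the action of $(\CC/\Lambda,\{0\})$ with $ds_0=\abs{dz}$, and let $\disc\Lambda=g_2^3-27g_3^2$. Since $S(c\Lambda)=S(\Lambda)+\log\abs c$, the number
\begin{equation}\label{eq:Phi}
 \Phi(\tau)=1-S(\Lambda)-\tfrac1{12}\log\abs{\disc\Lambda},
 \qquad\Lambda=c(\ZZ+\ZZ\tau),
\end{equation}
does not depend on $c$. It is an $SL_2(\ZZ)$-invariant function on the upper half plane. Special values of the torus action were computed by Menotti \cite{Me}; we need the following relations.

\begin{lemma}\label{lem:cover}
We have $\Phi(\rho)=1-S^\flat(0,1)+\gamma_1$. If $\tau$ is a period ratio of $y^2=z(z-1)(z-\lambda)$, then
\begin{equation}\label{eq:04}
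 2\Phi(\tau)-\tfrac43\log2=2-S^\flat(0,1,\lambda)+\tfrac23\log\abs{\lambda(1-\lambda)} .
\end{equation}
\end{lemma}
\begin{proof}
Take $d=3$, $Z=\{0,1\}$, or $d=2$, $Z=\{0,1,\lambda\}$. Put $f=\prod_{a\in Z}(z-a)$ and $\beta=1-1/d$, so that $n\beta=2$ and $n=d\chi$. The curve $E\colon y^d=f(z)$ has genus one, with holomorphic differential $dz/y^{d-1}$. Let $\Lambda_E$ be its period lattice. With the origin at a ramification point, the $n$ ramification points form the group $\Lambda/\Lambda_E$, where $\Lambda=\Lambda_E/(1-e^{2\pi i/d})$. Their complement covers $\CC\setminus Z$ with degree $d$, and the punctured torus $\CC/\Lambda$ with degree $n$. On it $v=u+k$, where $k=\beta\log\abs f$.

Flat disks of radius $\eps$ about the ramification points correspond asymptotically to coordinate disks of radii
\[
 \delta_a=(\eps/d)^d\abs{f'(a)}^{d-1}\quad(a\in Z),\qquad\delta_\infty=(\eps/d)^d .
\]
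Write $L=\sum_{a\in Z}\log\abs{f'(a)}$ and $M=\sum_{a\in D}\log\delta_a=nd\log(\eps/d)+d\beta L$. Note that $\ell(\delta_a)=\ell(\eps)+\log d+o(1)$. On the complement of these disks in $\PP^1$ we have, up to $o(1)$,
\begin{align*}
 \frac1{2\pi}\int\bigl(\abs{\nabla u}^2+e^{2u}\bigr)
 &=S^\flat(Z)-M-2\chi\bigl(\ell(\eps)+\log d\bigr),\\
 \frac1{2\pi}\int\bigl(\abs{\nabla v}^2-\abs{\nabla u}^2\bigr)
 =\frac1{2\pi}\oint(2u+k)\,\partial_{\mathbf n}k
 &=\beta(2-\beta)M-\beta^2L .
\end{align*}
In the second line the flux of $k/2\pi$ is $-\beta$ at each $a\in Z$ and $2-\beta$ at $\infty$, so the terms in $\ell$ cancel. The sum of the two lines is $\chi$ times the integral term of \eqref{eq:S} for $\CC/\Lambda$. Therefore
\[
 S(\Lambda)=\bigl(S^\flat(Z)-\beta L\bigr)/\chi-\log d .
\]
If $d=2$, then $L=2\log\abs{\lambda(1-\lambda)}$ and $\Lambda$ is the period lattice of $dz/2y$, whose discriminant is $16\lambda^2(1-\lambda)^2$. If $d=3$, then $L=0$, and $z^2-z=y^3$ is a Weierstrass equation of discriminant $-27$ with invariant differential $dz/3y^2$. Hence $\abs{\disc\Lambda}=27/3^6$. Substituting in \eqref{eq:Phi} gives both formulas.
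\end{proof}

\section{Deligne pairing over a number field}
\label{sec:pairing}

\subsection{Reminder on singular metrics}

Let $Y$ be a regular projective model of $X$ over $\OO_K$, and $\bar L$ a line bundle on $Y$ with smooth metrics. For functions $w_\sigma\in W^{1,2}(X_\sigma)$, the self-intersection of $L$ with the metrics $e^{-w_\sigma}\norm\cdot$ is defined \cite{Bo} as
\begin{equation}\label{eq:bost}
 \bar L^2+\sum_\sigma\Bigl(2\int w_\sigma\,c_1(\bar L)-\frac1{2\pi}\int\abs{\nabla w_\sigma}^2\Bigr).
\end{equation}
This covers the hyperbolic metric on $\omega(D)$, and agrees there with the pairing of ref.\ \cite{Ku}.

Let $P_1,\dots,P_n$ be distinct sections of $Y$, and let $n_i=\pm1$. Choose a local coordinate $t$ at each point $P_{i,\sigma}$, and let $a_i$ be the degree of $P_i^*\omega_Y$ for the norms with $\norm{dt}=1$. Metrize $\OO(\sum n_iP_i)$ by $\norm1_\sigma=e^{-v_\sigma}$. We assume that $v_\sigma$ is locally $W^{1,2}$ away from these points, and that $v_\sigma=-n_i\log\abs t+w_{i,\sigma}$ near $P_{i,\sigma}$, with $w_{i,\sigma}\in W^{1,2}$.

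\begin{lemma}\label{lem:self}
The self-intersection of this metrized line bundle is
\[
 \sum_{i\neq j}n_in_j(P_i\cdot P_j)_\fin-\sum_ia_i
 +\sum_\sigma\lim_{\eps\to0}\Bigl(-\frac1{2\pi}\int_{X_{\sigma,\eps}}\abs{\nabla v_\sigma}^2
 -n\log\eps+2\sum_in_i\bar w_{i,\sigma}(\eps)\Bigr).
\]
\end{lemma}
\begin{proof}
Suppose first that the metric is smooth. By adjunction, the degree of the bundle on $P_i$ is
\[
 \sum_{j\neq i}n_j(P_i\cdot P_j)_\fin-n_ia_i+\sum_\sigma w_{i,\sigma}(0).
\]
The self-intersection is the sum of these degrees with signs $n_i$, plus $\sum_\sigma\frac1{2\pi}\int v_\sigma\Delta v_\sigma$. Green's formula gives
\[
 \frac1{2\pi}\int_{X_\eps}v\Delta v=-\frac1{2\pi}\int_{X_\eps}\abs{\nabla v}^2
 -n\log\eps+\sum_in_iw_i(0)+o(1),
\]
which proves this case. Now add a function $w\in W^{1,2}$ to $v$. By Green's formula again, the limit in the statement changes by $\frac1\pi\int_{X\setminus D}w\Delta v-\frac1{2\pi}\int\abs{\nabla w}^2$. This is the change prescribed by \eqref{eq:bost}.
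\end{proof}

\subsection{The height in terms of the action}

If $g\geq1$, we take for $Y$ the minimal regular model, which we may assume semistable. If $g=0$, we take $Y=\PP^1_{\OO_K}$, with three of the marked points at $0,1,\infty$. Let $P_i$ be the closures of the marked points. For a closed point $x$ of $Y$, or a point infinitely near to one, let $m_x(D)$ be the number of sections $P_i$ passing through $x$, and $N(x)$ the order of the residue field. Set
\[
 \delta(D)=\sum_x\max\bigl(m_x(D)-1,0\bigr)\log N(x)\ \geq0 .
\]
Choose smooth metrics $ds_{0,\sigma}^2$. Let $\bar\omega$ be $\omega_Y$ with these metrics, and $S_\sigma(D)$ the corresponding actions.

\begin{proposition}\label{prop:height}
We have
\begin{equation}\label{eq:height}
 [K:\QQ]\,\hk(X,D)=\bar\omega^2+\sum_i\adeg P_i^*\bar\omega+\delta(D)
 +\sum_\sigma\bigl(\chi-S_\sigma(D)\bigr).
\end{equation}
\end{proposition}
\begin{proof}
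Blow up successively the points with $m_x\geq2$. Each is a smooth point of its fiber. We obtain a semistable model $\pi\colon Y'\to Y$ on which the sections are disjoint, and
\[
 \omega_{Y'}(D)=\pi^*\omega_Y(D)-\sum(m_x-1)E_x ,
\]
where $E_x$ is the total transform of the exceptional curve over $x$.

This bundle has nonnegative degree on every component of every fiber. Indeed, each exceptional component contains at least two nodes or marked points. For the other components we use minimality if $g\geq1$, and the three points $0,1,\infty$ if $g=0$. So the bundle is the pull-back of $\omega(D)$ from the stable model. The $E_x$ are orthogonal to each other and to pull-backs from $Y$, and $E_x^2=-\log N(x)$. Thus
\begin{equation}\label{eq:blow}
 [K:\QQ]\,\hk(X,D)=\omega_Y(D)_\hyp^2-\sum_{m_x\geq2}(m_x-1)^2\log N(x).
\end{equation}
Now $\omega_Y(D)_\hyp$ is the tensor product of $\bar\omega$ with $\OO(D)$, metrized by $\norm1=e^{-v_D}$. The intersection of these two factors is $\sum_i\adeg P_i^*\bar\omega-\sum_\sigma\frac1{2\pi}\int K_0v_D\,dA_0$. The square of the second is given by Lemma~\ref{lem:self}, with $a_i=\adeg P_i^*\bar\omega$ and $\bar w_i(\eps)=-\ell(\eps)+o(1)$. Finally, the hyperbolic area is $2\pi\chi$, and $\sum_{i\neq j}(P_i\cdot P_j)_\fin=\sum m_x(m_x-1)\log N(x)$. Adding up gives \eqref{eq:height}.
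\end{proof}

\begin{theorem}\label{thm:super}
Let $A,B\subset X(\overline\QQ)$ be finite sets such that $(X,A\cap B)$ is stable. Then
\[
 \hk(X,A\cup B)+\hk(X,A\cap B)\geq\hk(X,A)+\hk(X,B).
\]
The inequality is strict unless one of $A$, $B$ contains the other.
\end{theorem}
\begin{proof}
Apply \eqref{eq:height} to the four sets, with the same $Y$ and $\bar\omega$. If $g=0$ we take $0,1,\infty$ in $A\cap B$. The terms in $\bar\omega$ and $\chi$ cancel. The function $\delta$ satisfies the asserted inequality, since $m_x(D)$ is additive in $D$ and $m\mapsto\max(m-1,0)$ is convex. Theorem~\ref{thm:ssa} handles the remaining terms.
\end{proof}

\subsection{Genus zero and one}

\begin{proposition}\label{prop:low}
\begin{enumerate}
\item $\Phi(\rho)=\kappa_0+\gamma_1$.
\item Let $D=\{0,1,\infty,\lambda\}$, and let $\tau_\sigma$ correspond to $\sigma(\lambda)$ as in Lemma~\ref{lem:cover}. Then
\[
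 [K:\QQ]\,\hk(\PP^1,D)=\tfrac13\delta(D)+\sum_\sigma\bigl(2\Phi(\tau_\sigma)-\tfrac43\log2\bigr).
\]
\item Let $E$ be a semistable elliptic curve with minimal discriminant $\mathfrak D$ and period ratios $\tau_\sigma$. Then
\[
 [K:\QQ]\,\hk(E,\{0\})=\tfrac1{12}\log N\mathfrak D+\sum_\sigma\Phi(\tau_\sigma).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $D=Z\cup\{\infty\}$. The section $dz$ of $\omega_Y(D)$ has divisor $Z-\infty$ and norm $e^{-u}$. Apply Lemma~\ref{lem:self} with the coordinates $z-a$ and $1/z$. The degree $a_i$ equals $-2(a\cdot\infty)_\fin$ at $a\in Z$, and $0$ at $\infty$. We find
\[
 \omega_Y(D)_\hyp^2=\sum_{a\neq b\in Z}(a\cdot b)_\fin+\sum_\sigma\bigl(\chi-S^\flat(\sigma Z)\bigr).
\]
For $Z=\{0,1\}$ this says $\kappa_0=1-S^\flat(0,1)$, and (1) follows from Lemma~\ref{lem:cover}.

For (2), let $i_0,i_1,i_\infty$ be the intersection multiplicities above $\mathfrak p$ of the section $\lambda$ with $0,1,\infty$. The coefficient of $\log N\mathfrak p$ in $\delta(D)$ is $i_0+i_1+i_\infty$. By \eqref{eq:blow}, its coefficient in $[K:\QQ]\,\hk$ is
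\[
 i_0+i_1-i_\infty=\tfrac23\operatorname{ord}_{\mathfrak p}\bigl(\lambda(1-\lambda)\bigr)+\tfrac13(i_0+i_1+i_\infty).
\]
Now use the product formula and \eqref{eq:04}.

In genus one, write $E_\sigma=\CC/\Lambda_\sigma$ and take $ds_0=\abs{dz}$. Then $\bar\omega$ is pulled back from $\operatorname{Spec}\OO_K$, and the discriminant, as a section of $\omega^{12}$, shows that for every section $P$
\begin{equation}\label{eq:ell}
 \bar\omega^2=0,\qquad
 \adeg P^*\bar\omega=\tfrac1{12}\Bigl(\log N\mathfrak D-\sum_\sigma\log\abs{\disc\Lambda_\sigma}\Bigr).
\end{equation}
Together with \eqref{eq:height} and \eqref{eq:Phi} this gives (3).
\end{proof}

\section{The hexagonal torus}
\label{sec:hex}

\subsection{Comparison with a disk}

Put $U(r)=-\log\bigl(r(1-\log r)\bigr)$ for $0<r\leq1$, and $U(r)=0$ for $r\geq1$. This function is nonincreasing, and $U(\abs z)$ solves $\Delta U=e^{2U}$ on $0<\abs z<1$.

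\begin{lemma}\label{lem:disk}
If $D$ consists of $n$ points on a flat torus of area $n\pi$, then $S(D)\leq2n$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:min} to $v=U(\dist(\cdot,D))$. The integrand is almost everywhere $1+J(\dist(\cdot,D))$, where $J=U'^2+e^{2U}-1$ is nonnegative and vanishes for $r\geq1$. The integral of $J$ over the Voronoi cell of a point of $D$ is therefore at most its integral over the unit disk. The constant $1$ contributes the area of $n$ unit disks. With $s=1-\log r$ we have
\[
 \int_\eps^1(U'^2+e^{2U})\,r\,dr
 =\int_1^{1-\log\eps}\Bigl(1-\frac2s+\frac2{s^2}\Bigr)ds
 =-\log\eps-2\ell(\eps)+2+o(1).\qedhere
\]
\end{proof}

For $\tau=x+iy$, let $\Lambda_\tau$ be $\ZZ+\ZZ\tau$ rescaled to covolume $\pi$. Then
\begin{equation}\label{eq:split}
 \Phi=h-1+F,\qquad h(\tau)=-\tfrac12\log(4\pi y)-2\log\abs{\eta(\tau)},\qquad
 F(\tau)=2-S(\Lambda_\tau)\geq0 .
\end{equation}
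Here $\eta$ is Dedekind's function, and $h=-\frac1{12}\log\abs{\disc\Lambda_\tau}$ is the archimedean part of the Faltings height. Its value at $\rho$ is \cite{De1}
\[
 h(\rho)=-\tfrac12\log\bigl(3\,\Gamma(1/3)^6/(2\pi)^3\bigr)=-0.7487524\ldots
\]
Since $\Phi(\rho)=\kappa_0+\gamma_1=-1.7484496\ldots$, we get
\begin{equation}\label{eq:F}
 F(\rho)<0.00031 .
\end{equation}

\subsection{Localization}

We use the coordinate $w=(\tau-\rho)/(\tau-\bar\rho)$ and write $r=\abs w$. The stabilizer of $\rho$ acts by the rotations of order three. Suppose $H\geq0$ is harmonic on $\abs w<R$ and invariant under them. Harnack's inequality in the variable $w^3$ then gives
\begin{equation}\label{eq:harnack}
 H(w)-H(0)\geq-2(r/R)^3H(0).
\end{equation}

\begin{lemma}\label{lem:loc}
We have $h\geq h(\rho)$ everywhere, and $h-h(\rho)\geq0.44\,r^2$ for $r\leq0.03$. Every $\tau$ with $\Phi(\tau)\leq\Phi(\rho)$ is equivalent to a point with $r<0.03$.
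\end{lemma}
\begin{proof}
We recall the classical monotonicity of $h$ on the strip $0\leq x\leq1$, $y\geq\sqrt3/2$, which meets every orbit. With $Q=e^{-2\pi y}$ and $\sigma_1$ the sum of divisors,
\[
 h=\frac{\pi y}6-\frac12\log(4\pi y)+2\sum_{k\geq1}\frac{\sigma_1(k)}kQ^k\cos2\pi kx .
\]
On the strip $Q<0.00434$, $y^2Q<0.0033$ and $\sum_{k\geq2}k\sigma_1(k)Q^{k-1}<0.04$. As $\abs{\sin k\theta}\leq k\abs{\sin\theta}$, the derivative $h_x$ has the sign of $-\sin2\pi x$. Also $h_{yy}\geq1/(2y^2)-1.04\cdot8\pi^2Q>0$, and $\rho$ is a critical point by symmetry. So $h$ does not increase along the path that goes horizontally to $x=\frac12$ and then down to $\rho$. In particular $h\geq h(\rho)$.

Next, $h-h(\rho)=-\frac12\log(1-r^2)+P(w)$, where $P$ is harmonic and invariant and $P(0)=0$. For $r\leq0.8$ we have $P\geq\frac12\log0.36>-0.511$. Applying \eqref{eq:harnack} to $P+0.511$ gives $P\geq-2r^3$. Hence $h-h(\rho)\geq\frac12r^2-2r^3\geq0.44\,r^2$ for $r\leq0.03$.

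On the circle $r=0.03$ this bound equals $0.000396$. If $\tau$ lies in the strip and $\Phi(\tau)\leq\Phi(\rho)$, then $h(\tau)-h(\rho)<0.00031$ by \eqref{eq:split} and \eqref{eq:F}. The path from $\tau$ to $\rho$ cannot meet the circle, so $\tau$ lies inside it.
\end{proof}

\subsection{The Weil--Petersson metric near the hexagonal point}

We use the theorem of Zograf and Takhtajan \cite{ZT} that the action is a potential for the Weil--Petersson metric. For four points it states that $S^\flat(0,1,\lambda)$ is smooth in $\lambda$ and
\[
 -\partial_\lambda\partial_{\bar\lambda}S^\flat=\frac1{2\pi}\int\abs\mu^2\,dA_\hyp ,
\]
where $\mu$ is the harmonic Beltrami differential representing $\partial/\partial\lambda$.

\begin{lemma}\label{lem:wp}
For $r\leq0.1$, the Laplacian of $F$ in the coordinate $w$ satisfies $0\leq\Delta_wF\leq1$.
\end{lemma}
\begin{proof}
Let $e^{2u}\abs{dz}^2$ be the hyperbolic metric of the punctured torus $\CC/\Lambda_\tau$, and set $m=\frac1\pi\int e^{-2u}dx\,dy$.

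The vector $\partial/\partial\tau$ is represented by a constant Beltrami differential of modulus $1/(2\operatorname{Im}\tau)$. Its harmonic representative $\mu$ is the multiple of $e^{-2u}$ with the same integral. So $\int\abs\mu^2dA_\hyp=\pi/\bigl(4m(\operatorname{Im}\tau)^2\bigr)$. By the coverings in Lemma~\ref{lem:cover}, the corresponding integral on the four-punctured sphere is twice as large. Hence \eqref{eq:04} shows that the hyperbolic Laplacian of $\Phi$ is $1/(2m)$. That of $h$ is $1/2$, and therefore
\[
 \Delta_wF=\frac4{(1-r^2)^2}\Bigl(\frac1{2m}-\frac12\Bigr).
\]
It suffices to prove $0.72\leq m\leq1$.

\emph{The lattice.} Up to rotation, $\Lambda_\tau$ is the image of $\Lambda_\rho$ under a map $z\mapsto(z+\nu\bar z)/\sqrt{1-r^2}$ with $\abs\nu=r$. The shortest vectors of $\Lambda_\rho$ have squared length $a^2=2\pi/\sqrt3$. So a disk embeds in $\CC/\Lambda_\tau$ if its squared radius is at most $0.74<\frac{a^2}4\cdot\frac9{11}$. The equilateral triangles of $\Lambda_\rho$ map to triangles of area $\pi/2$, whose squared sides have mean $a^2(1+r^2)/(1-r^2)$. By the inequality of the means, their squared circumradius is at most $\frac{a^2}3(1.01/0.99)^3<1.29$. Put $b^2=1.29$. Then $\dist(z,\Lambda_\tau)<b$ for all $z$.

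\emph{Ahlfors' bound.} Let $U_b(s)=U(s/b)-\log b$. We claim that
\begin{equation}\label{eq:ahl}
 u(z)\geq U_b(\dist(z,\Lambda_\tau)).
\end{equation}
The difference of the two sides tends to zero at the puncture. If the claim fails, the right side minus the left has a positive maximum at some $z_0$. Let $p$ be a lattice point nearest to $z_0$. Since $U_b$ is nonincreasing, $U_b(\abs{z-p})-u(z)$ also has a positive local maximum at $z_0$. But its Laplacian there is $e^{2U_b}-e^{2u}>0$, a contradiction.

\emph{The bounds on $m$.} By \eqref{eq:ahl}, $e^{-2u}\leq b^2\xi^2(1-\log\xi)^2\leq b^2$, where $\xi=\dist(z,\Lambda_\tau)/b$. The disk of radius $3b/4$ is embedded, so
\[
 m\leq b^2-2b^4\int_0^{3/4}\bigl(1-\xi^2(1-\log\xi)^2\bigr)\xi\,d\xi
 <1.29-1.29^2\cdot0.178<1 .
\]
Here we used that $\xi^4(s^2/4+s/8+1/32)$, with $s=1-\log\xi$, is a primitive of $\xi^3s^2$.

Again by \eqref{eq:ahl}, the disk of radius $b/6$ has hyperbolic area at least $2\pi/(1+\log6)>0.358\cdot2\pi$. Its complement thus has hyperbolic area less than $0.642\cdot2\pi$, and flat area more than $0.964\pi$. The Cauchy--Schwarz inequality on the complement gives $m\geq0.964^2/1.284>0.72$.
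\end{proof}

\subsection{The minimum}

\begin{lemma}\label{lem:pot}
Let $G\geq0$ be of class $C^2$ on $\abs w\leq R$ and invariant under rotation by $2\pi/3$. If $0\leq\Delta G\leq1$, then
\[
 G(w)-G(0)\geq-\frac{r^2}5-2\Bigl(\frac rR\Bigr)^3\Bigl(G(0)+\frac{R^2}4\Bigr).
\]
\end{lemma}
\begin{proof}
Let $H$ be the harmonic function with the boundary values of $G$. Then $H\geq0$ and $H(0)\leq G(0)+R^2/4$. Averaging the Green function of the disk over the three rotations, we get
\[
 G(w)-G(0)=H(w)-H(0)+\frac1{6\pi}\int_{\abs z<R}
 \Bigl(\log\Bigl\lvert1-\frac{w^3}{z^3}\Bigr\rvert
 -\log\Bigl\lvert1-\frac{w^3\bar z^3}{R^6}\Bigr\rvert\Bigr)\Delta G(z)\,dx\,dy .
\]
For $0\leq c\leq1$, the function $\log\abs{1-ce^{i\theta}}$ has mean zero and mean square $\frac12\sum c^{2k}/k^2\leq c^2$. So its positive and negative parts each have mean at most $c/2$. For $\abs z<r$ we also have $\abs{1-w^3/z^3}\geq\abs{1-z^3/w^3}$. Integrating over the circles $\abs z=s$, the last term is at least
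\[
 -\frac16\Bigl(\int_0^r\frac{s^4}{r^3}ds+\int_r^R\frac{r^3}{s^2}ds+\int_0^R\frac{r^3s^4}{R^6}ds\Bigr)
 \geq-\frac{r^2}5 .
\]
We conclude by \eqref{eq:harnack}.
\end{proof}

\begin{theorem}\label{thm:hex}
For all $\tau$ we have $\Phi(\tau)\geq\kappa_0+\gamma_1$, with equality exactly on the orbit of $\rho$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:loc} we may assume $r<0.03$. Lemma~\ref{lem:wp} allows us to apply Lemma~\ref{lem:pot} to $F$ with $R=0.1$. Using \eqref{eq:F},
\[
 F-F(\rho)\geq-\bigl(0.2+60\cdot0.00281\bigr)r^2\geq-0.37\,r^2 .
\]
With Lemma~\ref{lem:loc} this gives $\Phi-\Phi(\rho)\geq0.07\,r^2$. The value $\Phi(\rho)$ is given by Proposition~\ref{prop:low}.
\end{proof}

\section{Curves of genus at least two}
\label{sec:high}

Here $g\geq2$, and $ds_0^2$ is the hyperbolic metric of the \emph{compact} surface.

\subsection{The cost of the punctures}

\begin{lemma}\label{lem:punct}
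We have $\chi-S(D)\geq n(\log2-1)$.
\end{lemma}
\begin{proof}
For $n=0$ both sides vanish. Otherwise let $V(s)=\log(\sinh s/s)$. On the unit disk, with $s=-\log\abs t$, the factor $e^{2V(s)}$ turns the hyperbolic metric into that of the punctured disk. Hence
\[
 v=V\bigl(-\log\tanh\tfrac12\dist(\cdot,D)\bigr)
\]
defines a cuspidal metric on $X\setminus D$. The integrand in \eqref{eq:S} is $1+\bigl(\abs{\nabla v}^2+e^{2v}-1-2v\bigr)$, and the constant contributes $2g-2$. The bracket is nonnegative, so the contribution of each Voronoi cell is at most that of the whole unit disk. Up to $o(1)$, with $\eps=2e^{-T}$, the latter is
\[
 \int_0^T\Bigl(V'^2+\frac{e^{2V}-1-2V}{\sinh^2s}\Bigr)ds
 =\Bigl[-s+2V'+2V\coth s\Bigr]_0^T=T+2-2\log(2T)+o(1).
\]
Therefore $S(D)\leq S[v]\leq2g-2+n(2-\log2)$.
\end{proof}

\subsection{Comparison with the Arakelov metric}

We compare the two metrics on $\omega$ through the heat kernel, following the method of Jorgenson and Kramer \cite{JK}. A rough bound suffices.

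\begin{lemma}\label{lem:ar}
The function $\psi=\log\bigl(\norm\cdot_\Ar/\norm\cdot_0\bigr)$ satisfies $\psi>-\frac13$.
\end{lemma}
\begin{proof}
Let $\mu$ and $\nu$ be the hyperbolic and Arakelov probability measures. Let $G_\mu$, $G_\nu$ be their Green functions, with singularity $-\log\dist(x,y)$ and mean zero. Put
\[
 f(x)=\int G_\mu(x,y)\,d\nu(y),\qquad
 I=\int f\,d\nu=\frac1{2\pi}\int\abs{\nabla f}^2\geq0,\qquad
 q(x)=\lim_{y\to x}\bigl(G_\mu(x,y)+\log\dist(x,y)\bigr).
\]
Then $G_\nu(x,y)=G_\mu(x,y)-f(x)-f(y)+I$, so the definition of the Arakelov metric gives $\psi=q-2f+I$. The two metrics have Chern forms $(2g-2)\mu$ and $(2g-2)\nu$. Hence $\psi-(2g-2)f$ is constant, and integration against $\mu$ shows that the constant is $\int q\,d\mu+I$. Eliminating $f$,
\[
 \psi=\frac{g-1}g\,q+\frac1g\int q\,d\mu+I\ \geq\ \min q .
\]

Let $K_t$ be the heat kernel of $X$, and $A=4\pi(g-1)$ the area. Let $k_t$ be the heat kernel of the hyperbolic plane on the diagonal, so that
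\[
 k_t=\frac1{2\pi}\int_0^\infty e^{-(1/4+s^2)t}s\tanh(\pi s)\,ds\leq\frac{e^{-t/4}}{4\pi t}.
\]
We have $G_\mu=2\pi\int_0^\infty(K_t-1/A)\,dt$, and the Green function of the plane is $-\log\tanh\frac12\dist$. Subtracting,
\[
 q(x)=\log2+2\pi\int_0^\infty\bigl(K_t(x,x)-1/A-k_t\bigr)dt .
\]
The sum over the deck group gives $K_t(x,x)\geq k_t$, and the spectral expansion gives $K_t(x,x)\geq1/A$. We use the first for $t\leq1$ and the second for $t\geq1$. Since $\int_1^\infty e^{-t/4}dt/t=1.0442\ldots$, we obtain $q\geq\log2-\frac12-0.523>-\frac13$.
\end{proof}

\begin{proposition}\label{prop:high}
If $g\geq2$, then $\hk(X,D)\geq-\frac23\chi$.
\end{proposition}
\begin{proof}
By Faltings' theorem \cite[Thm.~5]{Fa}, on the minimal semistable model $\omega_\Ar^2\geq0$, and $\adeg P^*\omega_\Ar\geq0$ for every section $P$. Passing to $\bar\omega$ adds $\sum_\sigma(2g-2)\int\psi_\sigma\,d(\mu+\nu)$ to the first number, and $\sum_\sigma\psi_\sigma(P)$ to the second. By \eqref{eq:height} and the last two lemmas,
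\[
 \hk(X,D)\geq-\tfrac23(2g-2)+n\bigl(\log2-\tfrac43\bigr)\geq-\tfrac23\chi .\qedhere
\]
\end{proof}

\section{Curves of least height}
\label{sec:main}

\subsection{Smooth curves}

\begin{theorem}\label{thm:main}
Every smooth stable $n$-pointed curve of genus $g$ over $\overline\QQ$ satisfies
\[
 \hk(X,D)\geq(2g-2+n)\,\kappa_0+(3g-3+n)\,\gamma_1 .
\]
Equality holds if and only if $(g,n)=(0,3)$, or $(g,n)=(1,1)$ and $j(X)=0$.

If $g=0$, the inequality holds with $\gamma_0$ in place of $\gamma_1$. Equality then holds if and only if $n=3$, or $D$ is projectively equivalent to $\{0,1,\infty,\rho\}$.
\end{theorem}
\begin{proof}
\emph{Genus zero.} The case $n=3$ is the definition of $\kappa_0$. By Proposition~\ref{prop:low}(2) and Theorem~\ref{thm:hex},
\[
 \hk(\PP^1,\{0,1,\infty,\lambda\})\geq2(\kappa_0+\gamma_1)-\tfrac43\log2=2\kappa_0+\gamma_0 .
\]
Equality requires $\lambda=\rho^{\pm1}$. For these values $\lambda$ and $1-\lambda$ are units, so $\delta(D)=0$ and equality does hold. For $n\geq5$, repeated use of Theorem~\ref{thm:super} gives
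\[
 \hk(\PP^1,D)-\kappa_0>\sum_{\lambda\in D\setminus\{0,1,\infty\}}
 \bigl(\hk(\PP^1,\{0,1,\infty,\lambda\})-\kappa_0\bigr)\geq(n-3)(\kappa_0+\gamma_0).
\]
Since $\gamma_0>\gamma_1$, both assertions follow for $g=0$.

\emph{Genus one.} For $n=1$, use Proposition~\ref{prop:low}(3) and Theorem~\ref{thm:hex}, and note that a semistable curve with $j=0$ has good reduction everywhere. For $n\geq2$, choose the lattices $\Lambda_\sigma$ of covolume $n\pi$. Then $-\frac1{12}\log\abs{\disc\Lambda_\sigma}=h(\tau_\sigma)+\frac12\log n$. Formulas \eqref{eq:height} and \eqref{eq:ell}, with Lemmas~\ref{lem:disk} and~\ref{lem:loc}, give
\[
 \hk(X,D)\geq n\bigl(h(\rho)-1+\tfrac12\log n\bigr)
 =n\bigl(\kappa_0+\gamma_1-F(\rho)+\tfrac12\log n\bigr)>n(\kappa_0+\gamma_1).
\]

\emph{Genus at least two.} The right side of the asserted inequality is
\[
 (g-1)(2\kappa_0+3\gamma_1)+n(\kappa_0+\gamma_1)<-2(g-1)-n=-\chi .
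\]
Proposition~\ref{prop:high} gives strict inequality.
\end{proof}

Let $f\colon X\to\PP^1$ be a map of degree $N$, unramified outside $\{0,1,\infty\}$, and let $D=f^{-1}\{0,1,\infty\}$. Take a regular model that dominates the stable model of $(X,D)$ and on which $f$ extends to a morphism to $\PP^1_{\OO_K}$. Let $L$ be the pull-back of $\omega_{\PP^1}(0+1+\infty)$. The pull-back of $\omega(D)$ from the stable model is $L+R_f$, where the vertical divisor $R_f$ is the logarithmic different of $f$. The following analogue of Minkowski's discriminant bound involves finite places only.

\begin{corollary}
We have $\bigl(R_f\cdot(R_f+2L)\bigr)_\fin\geq[K:\QQ]\,(N+g-1)\,\frac54\log3$.
\end{corollary}
\begin{proof}
The map $f$ is a local isometry for the hyperbolic metrics, so the left side equals $[K:\QQ]\bigl(\hk(X,D)-N\kappa_0\bigr)$. Moreover $\chi=N$ and $3g-3+n=N+g-1$.
\end{proof}

\subsection{The moduli space of stable curves}

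For a nodal stable curve $C$, the Deligne pairing with its norm is the tensor product of the pairings of the components of the normalization, the preimages of the nodes being marked. So $\hk(C)$ is the sum of the heights of these components. Let $s(C)$ be $3g-3+n$ minus the number of nodes, which is the dimension of the stratum containing $C$.

\begin{corollary}\label{cor:stable}
For all $C\in\Mbar_{g,n}(\overline\QQ)$ we have $\hk(C)\geq\chi\kappa_0+s(C)\gamma_1$. Moreover:
\begin{enumerate}
\item The least value of $\hk$ is $\chi\kappa_0$. It is attained exactly when all components are three-pointed lines.
\item If $g\geq1$, the next value is $\chi\kappa_0+\gamma_1$. It is attained exactly when one component is the one-pointed elliptic curve with $j=0$ and the others are three-pointed lines.
\item If $g=0$ and $n\geq4$, the next value is $\chi\kappa_0+\gamma_0$. It is attained exactly when one component is $(\PP^1,\{0,1,\infty,\rho\})$ and the others are three-pointed lines.
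\end{enumerate}
\end{corollary}
\begin{proof}
If the components have types $(g_i,n_i)$, then $\chi=\sum(2g_i-2+n_i)$ and $s(C)=\sum(3g_i-3+n_i)$. Apply Theorem~\ref{thm:main} to each component. Totally degenerate curves exist in every stable type. The curves in (2) and (3) are obtained by attaching the special component to one of them, or consist of that component alone.
\end{proof}

The pairing is a line bundle $\kappa_1$ on $\Mbar_{g,n}$, ample over $\ZZ$ \cite{Co}. Its metric is continuous, and has positive curvature on the interior \cite{Wo,Fr}; it is therefore semipositive. For an irreducible subvariety $W$ of dimension $d$ of the coarse moduli space, defined over $K$, set
\[
 \hk(W)=\frac{(\bar\kappa_1|_W)^{d+1}}{(d+1)\,[K:\QQ]\deg_{\kappa_1}W}.
\]

\begin{corollary}
For all $g$, $n$ and $W$ we have $\hk(W)\geq\chi\kappa_0+\frac58\,d\log3$.
\end{corollary}
\begin{proof}
For $1\leq i\leq d+1$, let $e_i$ be the supremum of $\inf_{W\setminus Z}\hk$ over closed subsets $Z\subset W$ of codimension at least $i$. Zhang's inequality \cite[Thm.~1.10]{Zh} states that $\hk(W)\geq(e_1+\dots+e_{d+1})/(d+1)$. Take for $Z$ the intersection of $W$ with the strata of dimension at most $d-i$. By Corollary~\ref{cor:stable}, $e_i\geq\chi\kappa_0+(d+1-i)\gamma_1$. The mean of these bounds is $\chi\kappa_0+d\gamma_1/2$.
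\end{proof}

\begin{thebibliography}{99}

\bibitem{Ahl} L.~V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. \textbf{43} (1938), 359--364.

\bibitem{Ald} E.~Aldrovandi, \emph{Hermitian-holomorphic Deligne cohomology, Deligne pairing for singular metrics, and hyperbolic metrics}, Int. Math. Res. Not. (2005), no.~17.

\bibitem{AB} R.~Andreasson and R.~J. Berman, \emph{Canonical heights, periods and the Hurwitz zeta function}, arXiv:2406.19785.

\bibitem{Bo} J.-B. Bost, \emph{Potential theory and Lefschetz theorems for arithmetic surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{32} (1999), 241--312.

\bibitem{Co} M.~Cornalba, \emph{On the projectivity of the moduli spaces of curves}, J. Reine Angew. Math. \textbf{443} (1993), 11--20.

\bibitem{De1} P.~Deligne, \emph{Preuve des conjectures de Tate et de Shafarevitch}, S\'em. Bourbaki, exp.~616, Ast\'erisque \textbf{121--122} (1985), 25--41.

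\bibitem{De2} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. \textbf{67} (1987), 93--177.

\bibitem{Fa} G.~Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. \textbf{119} (1984), 387--424.

\bibitem{Fr} G.~Freixas i Montplet, \emph{An arithmetic Riemann--Roch theorem for pointed stable curves}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 335--369, arXiv:0710.3374.

\bibitem{JK} J.~Jorgenson and J.~Kramer, \emph{Bounds on canonical Green's functions}, Compos. Math. \textbf{142} (2006), 679--700.

\bibitem{KR} D.~Kraus and O.~Roth, \emph{Strong submultiplicativity of the Poincar\'e metric}, arXiv:1603.06818.

\bibitem{Ku} U.~K\"uhn, \emph{Generalized arithmetic intersection numbers}, J. Reine Angew. Math. \textbf{534} (2001), 209--236.

\bibitem{LN} E.~H. Lieb and H.~Narnhofer, \emph{The thermodynamic limit for jellium}, J. Statist. Phys. \textbf{12} (1975), 291--310.

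\bibitem{Me} P.~Menotti, \emph{Accessory parameters for Liouville theory on the torus}, arXiv:1207.6884.

\bibitem{Wo} S.~A. Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. \textbf{31} (1990), 417--472; \emph{Cusps and the family hyperbolic metric}, Duke Math. J. \textbf{138} (2007), 423--443.

\bibitem{Yu} X.~Yuan, \emph{Modular heights of quaternionic Shimura curves}, arXiv:2205.13995.

\bibitem{Zh} S.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995), 281--300.

\bibitem{ZT} P.~G. Zograf and L.~A. Takhtajan, \emph{On Liouville's equation, accessory parameters, and the geometry of Teichm\"uller space for Riemann surfaces of genus $0$}, Math. USSR-Sb. \textbf{60} (1988), 143--161.

\end{thebibliography}

\end{document}
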